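\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
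\newtheorem*{keyprop}{Proposition \ref{prop:hensel}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{On splinters for the flat topologies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Noetherian ring is regular if and only if each of its finite covers is a cover for the fpqc topology. This answers a question of Andr\'e and Fiorot that was open in equal characteristic zero. We also prove that every finite cover is a cover for the fppf topology exactly when the ring is regular of dimension at most two. As a by-product, every complete local domain of dimension at least three has a finite extension with no small Cohen--Macaulay algebra. This includes the three-dimensional rings of mixed characteristic.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{finite cover} of a ring $R$ is a module-finite $R$-algebra $S$ for which $\Spec(S)\to\Spec(R)$ is onto. Finite covers are seldom flat, but they may still be coverings for the flat topologies. A ring map $R\to S$ is an \emph{fpqc cover} if some $S$-algebra is faithfully flat over $R$, and an \emph{fppf cover} if some $S$-algebra is faithfully flat and finitely presented over $R$. We call a Noetherian ring an \emph{fpqc splinter} (resp.\ an \emph{fppf splinter}) if all of its finite covers are fpqc covers (resp.\ fppf covers). Such a ring is a splinter in the usual sense, that is, a direct summand of each of its finite covers.

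Regular rings are fpqc splinters. This is a geometric form of the existence of big Cohen--Macaulay algebras, proved by Hochster and Huneke in equal characteristic \cite{HH92,HH95} and by Andr\'e in general \cite{And18}. Andr\'e and Fiorot asked which Noetherian rings have the same property \cite[\S0.5]{AF}. Singular splinters are plentiful: every normal Noetherian $\mathbb{Q}$-algebra is a splinter. Our first theorem says that there are no singular fpqc splinters.

\begin{mainthm}\label{thm:A}
A Noetherian ring is an fpqc splinter if and only if it is regular.
\end{mainthm}

In prime characteristic this is due to Andr\'e and Fiorot \cite{AF}, and it is a relative of Kunz's characterization of regularity by flatness of Frobenius \cite{Kun69}. More generally, regularity at the primes of positive residue characteristic can be deduced from work of Bhatt, Iyengar and Ma \cite[\S4]{BIM19}. Their method rests on the fact that the radical of a finitely generated ideal in a perfect ring has finite flat dimension \cite{AH97}.

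In equal characteristic zero, only special cases seem to have been known. Patankar \cite[\S6]{Pat} treated rings that have a regular finite extension, and obtained further results under additional conditions on the flat algebras. The usual tool in this characteristic is the trace, which splits a normal ring off its integral extensions. However, the flat algebra in the definition of an fpqc cover need not be integral over $S$, and $S$ need not be pure in it. Its flatness is therefore not inherited by $S$ or by any integral extension of $S$. Our proof uses neither the trace nor Frobenius, and is the same in all characteristics.

Andr\'e and Fiorot also showed by example that a finite cover of a regular ring can fail to be an fppf cover \cite[\S0.4]{AF}. Our second theorem determines when this happens.

\begin{mainthm}\label{thm:B}
A Noetherian ring is an fppf splinter if and only if it is regular of dimension at most two.
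\end{mainthm}

\noindent Neither theorem has an excellence hypothesis.

\subsection{Structure of the proofs}
A preliminary reduction uses the method by which Datta and Tucker showed that Henselizations of splinters are splinters \cite{DT}. Let $R$ be a normal domain and $R^+$ its absolute integral closure. By Zariski's Main Theorem, a quasi-finite extension of $R$ maps to a localization of $R^+$ near \emph{one} prime over a given prime of $R$. The automorphisms of $R^+$ then carry this map to \emph{all} such primes \cite[Lemma 3.1.5]{DT}. Datta and Tucker use this to compare contractions of ideals. We keep track of the ring maps themselves, and obtain the following reduction.

\begin{keyprop}
If a Noetherian local ring is an fpqc splinter (resp.\ an fppf splinter), then so is its Henselization.
\end{keyprop}

Over a Henselian local domain $R$, the ring $R^+$ is local, and every fppf cover is refined by a finite free algebra. Each theorem has its own main ingredient.

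For Theorem \ref{thm:A}, it is that the maximal ideal $\fm^+$ of $R^+$ satisfies $\fm^+\otimes_{R^+}\fm^+\cong\fm^+$ in every characteristic. This comes from factoring a difference of two squares (Lemma \ref{lem:squares}). As a consequence, a relation among the generators of the maximal ideal of $R$ becomes a Koszul relation in a finite extension $S$. If $R$ is singular, this prevents any $S$-module from being faithfully flat over $R$.

For Theorem \ref{thm:B}, it is that line bundles on the punctured spectrum of a Cohen--Macaulay ring of dimension at least three do not deform. We construct a finite cover that carries a family of line bundles which remains nontrivial on every further finite cover. This also has a consequence for \emph{small Cohen--Macaulay algebras}, that is, module-finite algebras that are nonzero maximal Cohen--Macaulay modules.

\begin{mainthm}\label{thm:C}
Every complete Noetherian local domain of dimension at least three has a module-finite normal extension domain that admits no small Cohen--Macaulay algebra.
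\end{mainthm}

In equal characteristic zero, the trace shows that a normal domain which is not Cohen--Macaulay has no small Cohen--Macaulay algebra. In prime characteristic, examples were found by Sannai and Singh in the graded category \cite{SS12} and by Bhatt among complete local rings \cite{Bha14}. Shimomoto and Tavanfar gave examples of mixed characteristic in dimensions at least four \cite{ST}. We know of no earlier example of mixed characteristic and dimension three.

\subsection{Outline of the paper}
Section \ref{sec:properties} contains the formal properties of fpqc and fppf splinters, the version of the Datta--Tucker lemma that we need, and a summary of acyclic closures. The three theorems are proved in Section \ref{sec:proofs}. Section \ref{sec:questions} lists some questions raised by the proofs.

\subsection{Conventions}
Rings are commutative and unital, and local rings are Noetherian only when we say so. Quasi-finite maps are of finite type. For a domain $R$, the ring $R^+$ is the integral closure of $R$ in a fixed algebraic closure of $\Frac(R)$. A \emph{finite extension domain} of $R$ is a domain that contains $R$ and is finite as an $R$-module. The letter $\tau$ stands for either fpqc or fppf.

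\section{Properties of fpqc and fppf splinters}\label{sec:properties}

\subsection{Basic properties}

\begin{lemma}\label{lem:covers}
Let $R\to S\to S'$ be ring maps.
\begin{enumerate}
\item If $R\to S$ is a $\tau$-cover, then so is each of its base changes.
\item If $R\to S'$ is a $\tau$-cover, then so is $R\to S$.
\item If $R\to S$ and $S\to S'$ are $\tau$-covers, then so is $R\to S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) follow from the definition. For (3), let $B$ be an $S$-algebra that is faithfully flat over $R$, and let $B'$ be an $S'$-algebra that is faithfully flat over $S$. The $S'$-algebra $B\otimes_SB'$ is faithfully flat over $B$, hence over $R$. The same argument applies to finite presentation.
\end{proof}

If $R$ is a domain, a finite cover of $R$ has a prime over $(0)$, and the quotient by this prime embeds in $R^+$. By Lemma \ref{lem:covers}(2), the $\tau$-splinter condition for $R$ can thus be tested on the finite extension domains inside $R^+$.

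\begin{lemma}\label{lem:local}
A $\tau$-splinter $R$ is normal, and $R_\fp$ is a $\tau$-splinter for each prime $\fp$.
\end{lemma}

\begin{proof}
Faithfully flat maps are pure, so $\tau$-covers are pure. A pure finite map of Noetherian rings splits as a map of modules. Hence $R$ is a splinter, and therefore normal \cite[\S2.1]{DT}.

A finite product of rings is a $\tau$-splinter exactly when each factor is, so we may assume that $R$ is a domain. Since $(R_\fp)^+=(R^+)_\fp$, a finite extension domain of $R_\fp$ has the form $S_\fp$ for a finite extension domain $S$ of $R$. Now use Lemma \ref{lem:covers}(1).
\end{proof}

One implication of Theorem \ref{thm:A} is the following known result.

\begin{theorem}[{\cite{And18}; see also \cite[\S0.4]{AF}}]\label{thm:andre}
If $R$ is a regular Noetherian ring and $S$ is a finite cover of $R$, then some $S$-algebra is faithfully flat over $R$.
\end{theorem}

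Over a Henselian base, fppf covers have a concrete description.

\begin{lemma}\label{lem:free}
Let $(R,\fm)$ be a Henselian Noetherian local ring, and let $R\to S$ be an fppf cover. Then some nonzero $S$-algebra is finite and free as an $R$-module.
\end{lemma}

\begin{proof}
Let $B$ be an $S$-algebra that is faithfully flat and finitely presented over $R$. By \cite[IV, Corollaire 17.16.2]{EGA}, there is a $B$-algebra $B_1$ that is quasi-finite and faithfully flat over $R$. Since $R$ is Henselian, $B_1=B_2\times C$, where $B_2$ is finite over $R$ and $C=\fm C$ \cite[Tag 04GG]{Stacks}. The factor $B_2$ is flat, hence free. It is nonzero because $B_1\neq\fm B_1$.
\end{proof}

\subsection{Absolute integral closure and quasi-finite covers}
The next proof is the argument of \cite[Lemma 3.1.5]{DT}, with ring maps in place of ideal membership. Related statements appear in Artin's work on $R^+$ \cite{Art71} and in the theory of the qfh topology \cite[\S10]{SV96}.

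\begin{lemma}[cf.\ {\cite[Lemma 3.1.5]{DT}}]\label{lem:transfer}
Let $R$ be a Noetherian normal domain, and let $R\subseteq T$ be a quasi-finite extension of domains that is surjective on spectra.
\begin{enumerate}
\item There are a finite extension domain $S$ of $R$, elements $g_1,\dots,g_r$ that generate the unit ideal of $S$, and $R$-algebra maps $T\to S_{g_i}$ for all $i$.
\item If $R$ is a $\tau$-splinter, then $R\to T$ is a $\tau$-cover.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The field $\Frac(T)$ is finite over $\Frac(R)$, so we may regard $T$ as a subring of $\Frac(R^+)$. Let $\overline{T}\subseteq R^+$ be the integral closure of $R$ in $T$.

Fix a prime $\fP$ of $R^+$, and choose a prime $\fq$ of $T$ over $\fp=\fP\cap R$. Zariski's Main Theorem \cite[Tag 00Q9]{Stacks} gives $g\in\overline{T}$ with $g\notin\fq$ and $T_g=\overline{T}_g$. Then $T_g\subseteq R^+_g$ is an integral extension, so some prime of $R^+_g$ lies over $\fq T_g$. It corresponds to a prime $\fQ$ of $R^+$ that lies over $\fp$ and does not contain $g$. Because $R$ is normal, there is $\sigma\in\Aut(R^+/R)$ with $\sigma(\fQ)=\fP$ \cite[Chapter V, \S2.3, Proposition 6]{Bou89}. We obtain an $R$-algebra map
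\[
T\subseteq R^+_g\xrightarrow{\ \sigma\ }R^+_{\sigma(g)},\qquad\text{with }\sigma(g)\notin\fP.
\]
Since $\fP$ was arbitrary, there are $g_1,\dots,g_r$ that generate the unit ideal of $R^+$, together with $R$-algebra maps $T\to R^+_{g_i}$. As $T$ is of finite type over $R$, these data are defined over a finite extension domain $S\subseteq R^+$.

(2) The map $R\to S$ is a $\tau$-cover by hypothesis, and $S\to\prod_iS_{g_i}$ is faithfully flat and finitely presented. Their composition factors through $T$, so Lemma \ref{lem:covers} applies.
\end{proof}

\subsection{Acyclic closures}\label{subsec:tate}
Let $(R,\fm,k)$ be a Noetherian local ring. Let $\mathbf{x}=x_1,\dots,x_e$ be a minimal generating sequence of $\fm$, and let $K(\mathbf{x};R)$ be the Koszul complex, with exterior variables $\epsilon_1,\dots,\epsilon_e$. The ring $R$ is regular if and only if $H_1(K(\mathbf{x};R))=0$.

The \emph{acyclic closure} $G$ of $k$ is a strictly graded-commutative DG $R$-algebra that resolves $k$ \cite{Tat57}. It is built from $K(\mathbf{x};R)$ by adjoining divided power variables in even degrees and exterior variables in odd degrees. We use the following facts, for which see \cite[\S6.3]{Avr98}.
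\begin{enumerate}
\item[(a)] The $R$-module $G$ is free. It has a basis consisting of the monomials in the exterior variables and in the divided powers of the even variables.
\item[(b)] The boundaries of the variables of degree two are cycles of $K(\mathbf{x};R)$ whose classes form a $k$-basis of $H_1(K(\mathbf{x};R))$. Such a variable $v$ satisfies $\partial(v^{(n)})=\partial(v)\,v^{(n-1)}$ for $n\geq1$.
\item[(c)] The resolution is minimal: $\partial(G)\subseteq\fm G$.
\end{enumerate}
Statement (c) is a theorem of Gulliksen and Schoeller \cite{Gul68,Sch67}; see \cite[Theorem 6.3.5]{Avr98}.

\section{Proofs of the main theorems}\label{sec:proofs}

We first treat Henselizations, since both Theorem \ref{thm:A} and Theorem \ref{thm:B} are reduced to that case.

\subsection{Passage to the Henselization}

\begin{proposition}\label{prop:hensel}
If a Noetherian local ring $(R,\fm)$ is a $\tau$-splinter, then so is its Henselization $R^h$.
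\end{proposition}

\begin{proof}
By Lemma \ref{lem:local}, $R$ is a normal domain, and so $R^h$ is a Noetherian normal domain. Let $R^h\to S$ be a finite cover.

The ring $R^h$ is the filtered colimit of the \'etale $R$-algebras $R_1$ equipped with a prime $\fm_1$ over $\fm$ with trivial residue field extension. For a suitable such $R_1$, there is a finite $R_1$-algebra $S_1$ with $S\cong S_1\otimes_{R_1}R^h$. The ring $R_1$ is normal, and $R_1/\fm R_1$ is a finite product of fields. After inverting an element outside $\fm_1$, we may therefore assume that $R_1$ is a domain and that $\fm R_1=\fm_1$.

The map $R_1\to R^h$ is flat, hence injective. Since $S$ has a prime over $(0)\subseteq R^h$, the ring $S_1$ has a prime over $(0)\subseteq R_1$. Let $T$ be the quotient of $S_1$ by this prime. Then $R\subseteq T$ is a quasi-finite extension of domains. It is surjective on spectra, because $R\to R_1$ is faithfully flat and $R_1\subseteq T$ is finite. By Lemma \ref{lem:transfer}(2), there is a $T$-algebra $B$ that is faithfully flat over $R$, and also finitely presented over $R$ if $\tau$ is fppf.

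Since $R\to R_1$ is \'etale and $B$ is flat over $R$, it is flat over $R_1$ \cite[Tag 092C]{Stacks}. Thus $B\otimes_{R_1}R^h$ is an $S$-algebra that is flat over $R^h$. Its closed fiber is $B/\fm_1B=B/\fm B\neq0$, so it is faithfully flat. If $B$ is of finite type over $R$, then $B\otimes_{R_1}R^h$ is of finite type over the Noetherian ring $R^h$. Hence $R^h\to S$ is a $\tau$-cover.
\end{proof}

\subsection{The fpqc topology}
For radical ideals of perfect rings, the conclusion of the next lemma is a familiar consequence of the additivity of $p$-th roots. Square roots are not additive, but they are enough.

\begin{lemma}\label{lem:squares}
Let $A$ be a reduced ring, and let $I$ be an ideal in which every element is the square of an element of $I$. Then multiplication $I\otimes_AI\to I$ is an isomorphism.
\end{lemma}

\begin{proof}
Surjectivity is clear. Given $a,b\in I$, write $a=\alpha^2$ and $b=\beta^2$ with $\alpha,\beta\in I$. Then
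\[
a\otimes b=\alpha\otimes\alpha\beta^2=\alpha\beta\otimes\alpha\beta.
\]
So every simple tensor has the form $c\otimes c$ with $c\in I$. The formula also shows that $a\otimes b=b\otimes a$.

Now take two simple tensors. Write the first as $c\otimes c$ and the negative of the second as $d\otimes d$. Since $c\otimes d=d\otimes c$, their sum is
\[
c\otimes c-d\otimes d=(c+d)\otimes(c-d),
\]
which is again simple. By induction, every element of $I\otimes_AI$ is a simple tensor, and hence has the form $c\otimes c$. If such an element maps to zero, then $c^2=0$, and so $c=0$.
\end{proof}

A finite extension domain $S$ of a Henselian local domain $R$ is local, since it is a finite product of local rings. Hence $R^+$ is local, and its maximal ideal $\fm^+$ is the union of the maximal ideals of the finite extension domains $S\subseteq R^+$. Lemma \ref{lem:squares} applies to $\fm^+$.

\begin{lemma}\label{lem:kill}
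Let $(R,\fm)$ be a Henselian Noetherian local domain, let $\mathbf{x}$ minimally generate $\fm$, and let $z\in K_1(\mathbf{x};R)$ be a cycle. There are a finite extension domain $(S,\fn)$ of $R$ and a finite sequence $\mathbf{y}$ in $\fn$ such that $z$ is a boundary in $K(\mathbf{x},\mathbf{y};S)$.
\end{lemma}

\begin{proof}
Write $z=\sum_ja_j\epsilon_j$, so that $\sum_ja_jx_j=0$. Minimality of $\mathbf{x}$ gives $a_j\in\fm$. By Lemma \ref{lem:squares}, the element $\sum_ja_j\otimes x_j$ vanishes in $\fm^+\otimes_{R^+}\fm^+$. Tensor products commute with filtered colimits, so it vanishes in $\fn\otimes_S\fn$ for some finite extension domain $(S,\fn)$.

Choose $\mathbf{y}$ such that $\mathbf{x},\mathbf{y}$ generates $\fn$. Put $L=K(\mathbf{x},\mathbf{y};S)$, and let $Z\subseteq L_1$ be the module of cycles. Tensoring $0\to Z\to L_1\to\fn\to0$ with $\fn$ gives an exact sequence
\[
\fn\otimes_SZ\longrightarrow\fn\otimes_SL_1\longrightarrow\fn\otimes_S\fn.
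\]
The element $\sum_ja_j\otimes\epsilon_j$ maps to zero on the right, so it comes from the left. Its image under the multiplication map $\fn\otimes_SL_1\to L_1$ is $z$, and thus $z\in\fn Z$. Since $\fn$ annihilates $H_1(L)$, every element of $\fn Z$ is a boundary.
\end{proof}

The next step belongs to a known circle of ideas. In the language of Andr\'e--Quillen homology, Lemma \ref{lem:kill} kills a class in $H_2(R,k,k)$, where $k=R/\fm$. Majadas studied maps that vanish on this group as substitutes for Frobenius \cite{Maj}. That flat local maps kill no such class was proved by Avramov for Noetherian rings \cite{Avr75}, and extended beyond the Noetherian case by Alvite, Barral and Majadas \cite[\S2]{ABM}. We give a direct argument with divided powers that applies to arbitrary modules.

\begin{proposition}\label{prop:singular}
Let $(R,\fm,k)$ be a Henselian Noetherian local domain that is not regular. There is a finite extension domain $S$ of $R$ such that every $S$-module $M$ with $M\neq\fm M$ has infinite flat dimension over $R$.
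\end{proposition}

\begin{proof}
Let $G$ be the acyclic closure of $k$, as in Subsection \ref{subsec:tate}. Since $R$ is not regular, $G$ has a variable $v$ of degree two. Apply Lemma \ref{lem:kill} to $z=\partial(v)$ to obtain $(S,\fn)$ and $\mathbf{y}=y_1,\dots,y_m$. Consider the DG algebra
\[
D=G\otimes_RK(\mathbf{y};S).
\]
It is a free $S$-module with a basis of monomials, and it contains $L=K(\mathbf{x},\mathbf{y};S)$ as a DG subalgebra. Minimality of $G$ gives $\partial(D)\subseteq\fn D$.

Choose $w\in L_2$ with $\partial(w)=z$. Write $w=u_1+\dots+u_r$, where each $u_i$ is an $S$-multiple of a product of two exterior variables. The $u_i$ commute with each other, and $u_i\,\partial(u_i)=0$. Let $w_j$ be the $j$-th elementary symmetric function of $u_1,\dots,u_r$, with $w_0=1$ and $w_j=0$ for $j>r$. By the Leibniz rule and the identities $u_i\,\partial(u_i)=0$, we have
\[
\partial(w_j)=\sum_i\partial(u_i)\,w_{j-1}=z\,w_{j-1}\qquad(j\geq1).
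\]
For $n\geq1$, define
\[
c_n=\sum_{j=0}^n(-1)^jv^{(n-j)}w_j\in D_{2n}.
\]
This is a cycle, since
\[
\partial(c_n)=\sum_{j=0}^{n-1}(-1)^jz\,v^{(n-j-1)}w_j+\sum_{j=1}^n(-1)^jz\,v^{(n-j)}w_{j-1}=0.
\]
The terms of $c_n$ with $j>0$ involve exterior variables. Hence the coefficient of the basis element $v^{(n)}$ in $c_n$ is $1$.

Let $M$ be an $S$-module with $M\neq\fm M$. A power of $\fn$ lies in $\fm S$, so there is an element $\mu\in M\setminus\fn M$. The cycle $c_n\otimes\mu$ of $D\otimes_SM$ has $\mu$ as one of its coordinates, so it does not lie in $\fn(D\otimes_SM)$. All boundaries do lie there. Therefore
\[
H_{2n}(D\otimes_SM)\neq0\qquad\text{for all }n\geq1.
\]

Suppose that $M$ has finite flat dimension $s$ over $R$. The complex $G\otimes_RM$ computes $\Tor^R_*(k,M)$, so it has no homology in degrees above $s$. The complex $D\otimes_SM\cong(G\otimes_RM)\otimes_SK(\mathbf{y};S)$ is obtained from it by taking $m$ successive mapping cones. Hence it has no homology in degrees above $s+m$, a contradiction.
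\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Regular rings are fpqc splinters by Theorem \ref{thm:andre}. Conversely, let $R$ be an fpqc splinter. Regularity can be checked on the Henselizations of the local rings of $R$. By Lemma \ref{lem:local} and Proposition \ref{prop:hensel}, we may thus assume that $(R,\fm)$ is a Henselian local domain.

Suppose that $R$ is not regular, and take $S$ as in Proposition \ref{prop:singular}. By hypothesis, some $S$-algebra $B$ is faithfully flat over $R$. Then $B\neq\fm B$ and $B$ has flat dimension zero over $R$, which contradicts the choice of $S$.
\end{proof}

In prime characteristic, Frobenius detects all the singular points at once. In any characteristic, a single finite cover does the same as soon as the singular locus is closed.

\begin{corollary}
Let $R$ be a Noetherian domain whose regular locus is open. There is a finite extension domain $S$ of $R$ such that, for every prime $\fp$, the map $R_\fp\to S_\fp$ is an fpqc cover if and only if $R_\fp$ is regular.
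\end{corollary}

\begin{proof}
Let $\fp_1,\dots,\fp_r$ be the generic points of the singular locus. By Theorem \ref{thm:A} and the proof of Lemma \ref{lem:local}, there are finite extension domains $S_i\subseteq R^+$ such that $R_{\fp_i}\to(S_i)_{\fp_i}$ is not an fpqc cover. Let $S$ be the $R$-subalgebra of $R^+$ that they generate. If $R_\fp$ is singular, then $\fp$ contains some $\fp_i$, and Lemma \ref{lem:covers} shows that $R_\fp\to S_\fp$ is not an fpqc cover. If $R_\fp$ is regular, Theorem \ref{thm:andre} applies.
\end{proof}

\begin{remark}\label{rem:roots}
In Lemma \ref{lem:kill}, one can replace $R^+$ by its smallest $R$-subalgebra that is closed under square roots. So the ring $S$ in Proposition \ref{prop:singular} can be obtained by adjoining finitely many square roots in succession. One square root does not suffice in general. For example, the singular ring $R=\mathbb{C}[[x_1,\dots,x_5]]/(x_1^2+\dots+x_5^2)$ is factorial \cite[Expos\'e XI]{SGA2}. Its normalization in any quadratic field extension is $R[\sqrt{f}]$ for a squarefree element $f$, and this is a free $R$-module.
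\end{remark}

\subsection{The fppf topology}
In the next two results, $(R,\fm,k)$ is a regular local ring of dimension $d\geq3$, and $U$ is its punctured spectrum. We put $R'=R[[t]]$ and let $U'\subseteq\Spec(R')$ be the inverse image of $U$. We identify $U$ with the closed subscheme $t=0$ of $U'$. Since $\fm$ contains a sequence of length three that is regular on $R$ and on $R'$, we have
\begin{equation}\label{eq:depth}
H^0(U,\cO_U)=R,\quad H^0(U',\cO_{U'})=R',\quad H^1(U,\cO_U)=H^1(U',\cO_{U'})=0.
\end{equation}

The following lemma is a variant of Grothendieck's Lefschetz theorem for local Picard groups \cite[Expos\'e XI]{SGA2}. In equal characteristic, it reflects the fact that second local cohomology is the tangent space of Boutot's local Picard scheme \cite{Bou78}. The proof below needs no coefficient field.

\begin{lemma}\label{lem:rigid}
Let $B$ be an $R$-algebra that is finite and free as an $R$-module. Put $W=U\times_R\Spec(B)$ and $W'=U'\times_R\Spec(B)$. Then the restriction map $\Pic(W')\to\Pic(W)$ is injective.
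\end{lemma}

\begin{proof}
Let $\cN$ be a line bundle on $W'$ whose restriction to $W$ is trivial. Let $\pi\colon W'\to U'$ be the projection, and let $r$ be the rank of $B$. Then $\cF=\pi_*\cN$ is a vector bundle of rank $r$ on $U'$, and $\cF/t\cF\cong\cO_U^r$.

As $U'$ is quasi-affine, the dual of any vector bundle on $U'$ is globally generated. So every vector bundle on $U'$ is a subbundle of a trivial one. By \eqref{eq:depth}, its global sections form a finite $R'$-module. Choose an exact sequence of vector bundles $0\to\cF\to\cO_{U'}^a\to\cG\to0$. By \eqref{eq:depth} again, $H^1(U',\cF)$ is a quotient of $H^0(U',\cG)$, and is therefore finite over $R'$.

Multiplication by $t$ on $\cF$ gives an exact sequence
\[
H^0(W',\cN)\to H^0(W,\cN|_W)\to H^1(U',\cF)\xrightarrow{\ t\ }H^1(U',\cF)\to H^1(U,\cO_U^r)=0.
\]
Nakayama's lemma shows that $H^1(U',\cF)=0$. Hence a trivializing section of $\cN|_W$ lifts to a section $s\colon\cO_{W'}\to\cN$.

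The map $\pi_*s\colon\cO_{U'}^r\to\cF$ is an isomorphism modulo $t$. The line bundle $\det\cF$ is trivial, because $R'$ is factorial. So we may regard $\det(\pi_*s)$ as an element $h\in R'$. The image of $h$ in $H^0(U,\cO_U)=R$ is a unit, and thus $h$ is a unit of $R'=R[[t]]$. It follows that $\pi_*s$ is an isomorphism. Since $\pi$ is affine, so is $s$.
\end{proof}

The cover constructed next is modeled on the cone over the product of an elliptic curve with a projective line, a standard example of a normal ring that is not Cohen--Macaulay.

\begin{proposition}\label{prop:nofree}
There is a finite extension domain $S$ of $R$ such that no nonzero $S$-algebra is finite and free as an $R$-module.
\end{proposition}

\begin{proof}
\emph{Step 1: the cover.}
Let $E$ be the elliptic curve over $R$ with equation $y^2=x^3-x$ if $2\neq0$ in $k$, and with equation $y^2+y=x^3$ otherwise. Put $V=E\times_R(\PP^1_R)^{d-2}$, and consider the composition
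\[
V\longrightarrow(\PP^1_R)^{d-1}\longrightarrow\PP^{d-1}_R.
\]
The first map is induced by the double cover $x\colon E\to\PP^1_R$. The second sends $d-1$ binary linear forms to their product. Both maps are finite, flat and surjective.

Let $X$ be the blowup of $\Spec(R)$ at $\fm$. A regular system of parameters embeds $X$ in $\PP^{d-1}_R$. The closed fiber of $X$ is the exceptional divisor $\PP^{d-1}_k$, whose ideal sheaf is $\fm\cO_X\cong\cO_X(1)$. Define
\[
Y=X\times_{\PP^{d-1}_R}V,\qquad S=H^0(Y,\cO_Y).
\]
Then $Y$ is proper over $R$, and $Y\to X$ is finite, flat and surjective. The closed fiber of $Y$ is $V_k$. It is regular and integral, and it is an effective Cartier divisor on $Y$ by flatness of $Y\to X$. Every closed point of $Y$ lies on this divisor, so $Y$ is regular and connected, hence integral. Thus $S$ is a finite extension domain of $R$. The inverse image $Y_U$ of $U$ is finite over $U$, and so
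\[
Y_U=U\times_R\Spec(S).
\]

\emph{Step 2: a family of line bundles.}
Let $Y'=Y\times_R\Spec(R')$, and let $F\subseteq Y'$ be the subscheme defined by $\fm$. Then $F=V_{k[[t]]}$ is a regular integral effective Cartier divisor that contains all closed points of $Y'$. As before, $Y'$ is regular and integral. Moreover,
\[
Y'\setminus F=U'\times_R\Spec(S).
\]

The completion of $E$ along its zero section $O$ has coordinate ring $R[[t]]$, with $t=-x/y$. This gives a point $P\in E(R')$ that reduces to $O$ modulo $t$. Let $\cL$ be the pullback of $\cO_{E_{R'}}(P-O)$ under $Y'\to V_{R'}\to E_{R'}$. The restriction of $\cL$ to the locus $t=0$ is trivial.

We claim that $\cL|_{Y'\setminus F}$ has infinite order in $\Pic(Y'\setminus F)$. Suppose that its $n$-th power is trivial for some $n\geq1$. Since $Y'$ is regular and $F$ is a prime divisor, $\cL^n\cong\cO_{Y'}(aF)$ for some integer $a$. As $d\geq3$, there is a projective line $C\subseteq V_k$ that is contracted by the projection to $E_k$. The bundle $\cL$ has degree zero on $C$. The bundle $\cO_{Y'}(-F)$ is the pullback of $\cO_{\PP^{d-1}}(1)$, so it has positive degree on $C$. Hence $a=0$, and $\cL^n$ is trivial.

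Restrict $\cL^n$ to $F=E_{k[[t]]}\times(\PP^1)^{d-2}$, and then to a copy of $E_{k((t))}$. We find that $nP=O$ in $E(k((t)))$. However, the map $\Spec k[[t]]\to E_k$ given by $P$ is the map from the completed local ring at the origin. So $\Spec k((t))$ maps to the generic point of $E_k$, which does not lie in the finite subscheme $E_k[n]$. This proves the claim.

\emph{Step 3: conclusion.}
Suppose that $B$ is a nonzero $S$-algebra that is finite and free over $R$, and define $W$ and $W'$ as in Lemma \ref{lem:rigid}. The map $S\to B$ induces a finite morphism $\rho\colon W'\to Y'\setminus F$. The bundle $\rho^*\cL$ is trivial on $W$, so it is trivial by Lemma \ref{lem:rigid}.

Let $W'_0$ be an irreducible component of $W'$, with its reduced structure. It dominates $U'$, because $W'$ is flat over $U'$. Since $Y'\setminus F$ is integral and finite over $U'$, the map $W'_0\to Y'\setminus F$ is finite and surjective. Let $n$ be its generic degree. The target is normal, so there is a norm map on Picard groups, whose composition with pullback is the $n$-th power map \cite[II, \S6.5]{EGA}. Therefore $\cL^n|_{Y'\setminus F}$ is trivial, which contradicts Step 2.
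\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $R$ be regular of dimension at most two. To see that $R$ is an fppf splinter, we may assume that it is a domain and consider a finite extension domain $S$. The double dual $S^{**}$ of the $R$-module $S$ is the intersection in $\Frac(S)$ of the rings $S_\fp$, where $\fp$ runs over the primes of $R$ of height at most one. Hence $S^{**}$ is an $S$-algebra. It is a nonzero finite reflexive $R$-module. Over a regular domain of dimension at most two, such a module is projective of positive rank. So $R\to S$ is an fppf cover.

Conversely, let $R$ be an fppf splinter. Then $R$ is an fpqc splinter, so it is regular by Theorem \ref{thm:A}. Suppose that $R$ has a prime $\fp$ of height at least three. By Lemma \ref{lem:local} and Proposition \ref{prop:hensel}, the regular local ring $(R_\fp)^h$ is an fppf splinter. By Lemma \ref{lem:free}, each of its finite covers maps to a nonzero finite free algebra. This contradicts Proposition \ref{prop:nofree}.
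\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $A$ be a complete Noetherian local domain of dimension at least three. By Cohen's structure theorem, $A$ is a finite extension domain of a complete regular local ring $R$. Take $S$ as in Proposition \ref{prop:nofree}, and embed both $A$ and $S$ in $R^+$. Let $A_1$ be the normalization of the subring that they generate. Since $R$ is complete, $A_1$ is local and finite over $R$, hence finite over $A$.

A small Cohen--Macaulay algebra over $A_1$ would be a maximal Cohen--Macaulay $R$-module, hence free over $R$ by the Auslander--Buchsbaum formula. It would also be a nonzero $S$-algebra. No such algebra exists.
\end{proof}

\section{Some open questions}\label{sec:questions}

The proofs leave several matters undecided.

\medskip
\noindent\textbf{Question 1:} For a singular normal local domain $R$, what is the least generic degree of a finite extension domain that is not an fpqc cover?

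\medskip
By Remark \ref{rem:roots}, this number can exceed two. We do not know its value for quadric cones of large dimension.

\medskip
\noindent\textbf{Question 2:} Let $R$ be a complete local domain of equal characteristic zero, and let $k^+=R^+/\fm^+$. For which $i$ does $\Tor_i^{R^+}(k^+,k^+)$ vanish?

\medskip
Lemma \ref{lem:squares} gives vanishing for $i=1$ and $i=2$. Its proof uses the factorization of a quadratic form of rank two, and we do not see how to extend it to higher degrees.

\medskip
\noindent\textbf{Question 3:} Which complete normal local domains of dimension three and positive residue characteristic have a small Cohen--Macaulay algebra?

\medskip
The proof of Proposition \ref{prop:nofree} shows that a deformation of the trivial line bundle on the punctured spectrum is an obstruction if it has infinite order. We do not know whether there are other obstructions in this dimension.

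\end{document}
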